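# Virtual and twisted braid groups are linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the virtual braid group and the twisted virtual braid group on any number of strands have faithful finite-dimensional real representations. We also prove that pure virtual braid groups are residually torsion-free nilpotent, and that finite type invariants distinguish all virtual and twisted virtual braids. For virtual braids, these statements were previously known only up to three strands.

## 1. Introduction

Virtual links [Kau] are stable classes of links in thickened orientable surfaces. Bourgoin's twisted links [Bo] allow non-orientable surfaces too. Bourgoin extended the Jones polynomial and the link group to this setting, and showed that each misses information that the other sees. A basic problem is to find which classical tools keep their full strength in these theories.

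We solve this problem for two central tools of braid theory. Classical braid groups are linear [Bi, Kr], and classical braids are distinguished by finite type invariants (see [Bar]). We prove both statements for virtual and twisted braids.

The *virtual braid group* $VB_n$ is generated by the braid group $B_n=\langle\sigma_1,\dots,\sigma_{n-1}\rangle$ and the symmetric group $S_n=\langle\tau_1,\dots,\tau_{n-1}\rangle$, subject to
$$\sigma_i\tau_j=\tau_j\sigma_i\quad(|i-j|\ge2),\qquad \tau_i\tau_{i+1}\sigma_i=\sigma_{i+1}\tau_i\tau_{i+1}.$$
The *pure* subgroup $VP_n$ is the kernel of the map $VB_n\to S_n$ sending both $\sigma_i$ and $\tau_i$ to $\tau_i$.

The *twisted virtual braid group* $TVB_n$ is obtained by adding commuting involutions $\gamma_1,\dots,\gamma_n$, which are Bourgoin's bars. The element $\gamma_j$ commutes with $\sigma_i$ and $\tau_i$ for $j\ne i,i+1$, and
$$\tau_i\gamma_i=\gamma_{i+1}\tau_i,\qquad \tau_i\sigma_i\tau_i=\gamma_{i+1}\gamma_i\sigma_i\gamma_i\gamma_{i+1}.$$
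The last relation is Bourgoin's move T3. Twisted links are closures of these braids, uniquely up to Markov moves [NPK].

### Previous results

Linearity of $VB_n$ was known for $n\le3$ [BN, B+]. The case $n>3$ is posed in the problem list [FIKM], and is recorded as open in [BCP, BP, BN]. To my knowledge, even residual finiteness was unknown for $n\ge4$. Ocampo [Oc] recently proved linearity of the universal virtual braid groups, in which the braid relation between classical crossings is omitted.

Bardakov, Mikhailov, Vershinin and Wu [BMVW] proved that $VP_3$ is residually torsion-free nilpotent. They deduced that finite type invariants distinguish pure virtual braids on three strands.

### New results

**Theorem A.** *For every $n$, the groups $VB_n$ and $TVB_n$ embed in $GL_N(\mathbb R)$ for some $N$.*

**Theorem B.** *The orientation double cover defines an injective homomorphism $\psi:TVB_n\to VB_{2n}$.*

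Let $\mathcal J$ be the two-sided ideal of $\mathbb Q[VB_n]$, or of $\mathbb Q[TVB_n]$, generated by the elements $\sigma_i^{\pm1}-\tau_i$. Following [GPV, BB], a rational-valued invariant has *finite type* if its linear extension vanishes on a power of $\mathcal J$.

**Theorem C.** *For every $n$, the group $VP_n$ is residually torsion-free nilpotent. Any two distinct elements of $VB_n$, or of $TVB_n$, are distinguished by a finite type invariant.*

By the theorems of Malcev, Tits and Lipton–Zalcstein [LZ] on linear groups, $VB_n$ and $TVB_n$ are therefore residually finite, satisfy the Tits alternative, and have word problem solvable in logarithmic space for each fixed $n$. Theorem C implies that $VP_n$ is bi-orderable.

### The underlying Artin group

For a finite set $I$, let $A(I)$ be the group generated by the *arrows* $x_{ij}$, for $i\ne j$ in $I$, with relations
$$x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}x_{ij}=x_{jk}x_{ij}x_{jk}.\tag{1}$$
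Here distinct letters denote distinct indices. By a theorem of Rabenda (see [BB] and [BP, Proposition 3.1]),
$$VB_n=A(\{1,\dots,n\})\rtimes S_n,$$
where $S_n$ permutes indices and $\sigma_i=x_{i,i+1}$. By van der Lek [vdL], the subgroup $A_X$ generated by a set $X$ of arrows is presented by the relations (1) among those arrows. Directed paths and cycles will always be simple, and cycles will have length at least three.

Section 2 reduces linearity to finding matrix coefficients that detect certain double cosets in path and cycle subgroups. These coefficients must come from representations of the whole group. Sections 3 and 4 construct them by inserting extra strands and using a quantum $R$-matrix. Section 5 treats twisted braids. Section 6 proves Theorem C by a separate argument.

## 2. A linearity criterion

Let $G$ be a group given by a presentation with finite generating set $S$. Write $G_X$ for the subgroup generated by $X\subset S$, and $X-e$ for $X\setminus\{e\}$. Two distinct generators are *unrelated* if no relator involves both. A *clique* is a subset of $S$ with no unrelated pair.

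**Definition.** A *framed representation* is a finite-dimensional real representation $\rho$ of $G$, with vectors $v_e$ and covectors $\ell_e$ for $e\in S$, such that

- $v_e$ and $\ell_e$ are fixed by $G_{S-e}$;
- $\ell_e(v_f)=0$ for all $e,f\in S$.

Put $[g]_{ef}=\ell_e(\rho(g)v_f)$. This number depends only on the double coset $G_{S-e}\,g\,G_{S-f}$, and it vanishes on $G_{S-e}G_{S-f}$. The representation *detects* $X\subset S$ if, for all $e,f\in S$,
$$g\in G_X\setminus G_{X-e}G_{X-f}\quad\Longrightarrow\quad[g]_{ef}\ne0.$$

Finitely many framed representations can be combined without losing a nonzero coefficient. Take their direct sum, with $v_e=\sum_i v_e^i$ and $\ell_e=\sum_i c_i\ell_e^i$. Choose the real numbers $c_i$ linearly independent over the countable field generated by all the coefficients $[g]^i_{ef}$. We call this a *generic sum*.

We also need to deform framed representations. The idea of conjugating one factor of an amalgam by a transcendental matrix goes back to Shalen [Sh]; see [DT] for recent developments.

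Let $a,b$ be unrelated. Set
$$\nu=v_a\otimes\ell_b+v_b\otimes\ell_a,\qquad u=1+t\nu\quad(t\in\mathbb R).$$
Then $\nu^2=0$, and $u$ fixes every $v_e$ and $\ell_e$. Moreover, $u$ commutes with $\rho(e)$ for $e\ne a,b$. Define the *bending* $\rho_t$ by
$$\rho_t(a)=u\rho(a)u^{-1},\qquad \rho_t(e)=\rho(e)\quad(e\ne a).$$
This agrees with $\rho$ on $S-a$ and with $u\rho u^{-1}$ on $S-b$. Every relator omits $a$ or $b$, so $\rho_t$ is a representation. It is framed by the same vectors and covectors. Its coefficients $[g]^t_{ef}$ are polynomials in $t$ with constant term $[g]_{ef}$.

For $c\in\{a,b\}$, let $c^*$ be the other element of $\{a,b\}$.

**Lemma 2.1.** *Let $m\ge2$, let $c_1,\dots,c_m$ alternate between $a$ and $b$, and let $g_i\in G_{S-c_i^*}$. The coefficient of $t^{m-1}$ in $[g_1\cdots g_m]^t_{ef}$ is*
$$\pm[g_1]_{ec_1}[g_2]_{c_2c_2}\cdots[g_{m-1}]_{c_{m-1}c_{m-1}}[g_m]_{c_mf}.$$

*Proof.* The outer factors $u^{\pm1}$ are absorbed by $\ell_e$ and $v_f$. Thus the polynomial is
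$$\ell_e\,\rho(g_1)(1\pm t\nu)\rho(g_2)\cdots(1\pm t\nu)\rho(g_m)\,v_f.$$
Since $g_i$ fixes $v_{c_i^*}$, we have $\ell_d\,\rho(g_i)\nu=[g_i]_{dc_i}\ell_{c_i^*}$ for every $d\in S$. Apply this from left to right, using $c_i^*=c_{i+1}$. ∎

The next lemma holds for any group with an indexed family of generators.

**Lemma 2.2.** *Let $a,b\in X$ be distinct, and let $g\in G_X\setminus G_{X-e}G_{X-f}$. There are an alternating sequence $c_1,\dots,c_m$ in $\{a,b\}$, with $m\ge1$, and a product $g_1\cdots g_m\in G_{X-e}\,g\,G_{X-f}$ such that*
$$g_i\in G_{X_i}\setminus G_{X_i-e_i}G_{X_i-f_i}.$$
*Here $X_i=X-c_i^*$, $e_1=e$, $f_m=f$, and all other $e_i$ and $f_i$ equal $c_i$.*

*Proof.* Choose a product in the double coset with each factor in $G_{X-a}$ or $G_{X-b}$, and with $m$ minimal. The factors alternate between these two subgroups, which defines the $c_i$. If $m=1$, the conclusion follows from the hypothesis on $g$.

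Suppose $m\ge2$. An element of $G_{X-a-b}$ can be absorbed into a neighboring factor, so no middle factor lies in this subgroup. If $g_1=hk$ with $h\in G_{X_1-e}$ and $k\in G_{X-a-b}$, we can discard $h$ and absorb $k$, contradicting minimality. The last factor is treated in the same way. ∎

**Theorem 2.3.** *Suppose every clique is detected by some framed representation. Then one framed representation detects every subset of $S$, and it is faithful.*

*Proof.* A generic sum detects all cliques. Among framed representations that do so, choose $\rho$ detecting as many subsets as possible. Suppose $X$ is a minimal undetected subset. It contains an unrelated pair $a,b$.

Bend along this pair, choosing $t$ outside the roots of the countably many nonzero polynomials $[g]^t_{ef}$. Then $\rho_t$ detects every subset that $\rho$ detects.

Let $g\in G_X\setminus G_{X-e}G_{X-f}$ and apply Lemma 2.2. Since $\rho$ detects $X-a$ and $X-b$, every $[g_i]_{e_if_i}$ is nonzero. Hence $[g]^t_{ef}$ is a nonzero polynomial: use its constant term if $m=1$, and Lemma 2.1 otherwise. So $\rho_t$ also detects $X$, a contradiction.

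Finally, let $g\ne1$. Choose a minimal $X$ with $g\in G_X$, and choose $e\in X$. Then $g\notin G_{X-e}$, so $[g]_{ee}\ne0=[1]_{ee}$. Thus $\rho(g)\ne1$. ∎

## 3. A trace that detects braids on a cycle

### 3.1. The Lawrence–Krammer–Bigelow representation

Fix algebraically independent real numbers $q,s$. Let $V$ be the real vector space with basis $|0\rangle,|1\rangle,\dots$, where $|j\rangle$ has degree $j$. A subscript $d$ on a tensor power denotes its part of total degree $d$. With balanced $q$-binomial coefficients and $|-1\rangle=0$, put
$$E|j\rangle=|j-1\rangle,\qquad F^{(r)}|j\rangle=\begin{bmatrix}j+r\\ j\end{bmatrix}_q\ \prod_{i=j}^{j+r-1}(sq^{-i}-s^{-1}q^i)\ |j+r\rangle.$$
Extend $E$ to tensor powers by
$$E(y\otimes|j\rangle)=sq^{-2j}Ey\otimes|j\rangle+y\otimes|j-1\rangle.$$
This is the Verma module of $U_q(\mathfrak{sl}_2)$ in the conventions of Jackson and Kerler [JK]. We use three known facts.

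**(a)** There is an invertible degree-preserving operator $R$ on $V\otimes V$ that satisfies the braid relation and commutes with $E$. In the resulting braid action, for $y\in(V^{\otimes k})_d$,
$$\sigma_1\cdots\sigma_k(y\otimes|j\rangle)=\sum_{r=0}^d q^{r(r-1)/2+2(d-r)(j+r)}\,s^{-(d-r)-k(j+r)}\,F^{(r)}|j\rangle\otimes E^ry.\tag{2}$$
For $k=1$ this is the definition of $R$ in [JK, §2]. The general case follows from the quasitriangularity identity $(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23}$ for the universal $R$-matrix used there.

**(b)** The $B_m$-module $W_m=\ker E\cap(V^{\otimes m})_2$ is the Lawrence–Krammer–Bigelow (LKB) representation with parameters $(s^2,-q^{-2})$, composed with the automorphism $\sigma_i\mapsto\sigma_i^{-1}$ [JK, Theorem 2].

**(c)** The LKB representation is faithful at algebraically independent parameters [Bi, Kr]. For suitable algebraically independent parameters of modulus one, it preserves a definite Hermitian form [Bu].

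It follows that, for $\beta\in B_m$,
$$\operatorname{tr}_{W_m}(\beta)=\dim W_m\quad\Longrightarrow\quad\beta=1.\tag{3}$$
Indeed, the equality is an identity of Laurent polynomials in the parameters, so it holds at the unitary parameters in (c). A unitary matrix whose trace equals its size is the identity.

### 3.2. Closing the strands into a cycle

Let $k\ge3$. View $B_{k+1}$ as the mapping class group of a disk with punctures $1,\dots,k$ placed counterclockwise on a circle, and one puncture at the center. For $i<k$, let $\sigma_i$ be the half twist about the circular arc from $i$ to $i+1$. Let $\sigma_k$ be the half twist about the radius from $k$ to the center. The braid
$$\omega=\sigma_1\cdots\sigma_{k-1}\sigma_k^2$$
rotates the circle by one step. Thus $\sigma_0=\omega\sigma_{k-1}\omega^{-1}$ is the half twist about the arc from $k$ to $1$.

For the directed cycle $Z=\{x_{12},\dots,x_{k-1,k},x_{k1}\}$, these half twists define a homomorphism
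$$\kappa:A_Z\to B_{k+1},\qquad x_{i,i+1}\mapsto\sigma_i,\quad x_{k1}\mapsto\sigma_0.$$
It is injective by Kent and Peifer [KP].

The next lemma replaces the central puncture by a twisted periodic boundary condition, a device familiar from spin chains [PS]. Put $z=q^2s^{-k-2}$.

**Lemma 3.1.** *The map*
$$p:W_{k+1}\to(V^{\otimes k})_2,\qquad \sum_{j=0}^2y_j\otimes|j\rangle\mapsto y_0,$$
*is an isomorphism. It commutes with $\sigma_1,\dots,\sigma_{k-1}$ and carries $\omega$ to the operator*
$$\Theta(y\otimes|j\rangle)=s^{-2}z^j\,|j\rangle\otimes y.$$

*Proof.* For $w=\sum y_j\otimes|j\rangle$ of degree two, the equation $Ew=0$ says
$$Ey_0=-s^{-1}y_1,\qquad Ey_1=-s^{-1}q^2y_2.$$
So $p$ is an isomorphism. It commutes with $\sigma_i$ for $i<k$, because these do not act on the last factor.

Substituting the two equations into (2) gives
$$\sigma_1\cdots\sigma_k\,w=\sum_{m=0}^2 c_m\,q^{2(2-m)m}s^{-(2-m)-km}\,|m\rangle\otimes y_m,$$
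where $c_0=1$, $c_1=1-s^{-1}(s-s^{-1})=s^{-2}$, and
$$\begin{aligned}c_2&=1-s^{-1}q^2(q+q^{-1})(sq^{-1}-s^{-1}q)+q^3s^{-2}(s-s^{-1})(sq^{-1}-s^{-1}q)\\&=q^4s^{-4}.\end{aligned}$$
Therefore, on $W_{k+1}$, the braid $\sigma_1\cdots\sigma_k$ agrees with the operator
$$y\otimes|m\rangle\mapsto s^{-2}(sz)^m\,|m\rangle\otimes y.\tag{4}$$

Apply (4) to $\sigma_kw\in W_{k+1}$. We see that $p(\omega w)$ depends only on the terms of $\sigma_kw$ with $|0\rangle$ in position $k$. By (2), $R(|j\rangle\otimes|j'\rangle)$ has a term with first factor $|0\rangle$ only when $j'=0$. That term is $s^{-j}|0\rangle\otimes|j\rangle$. Together with (4), this gives $p(\omega w)=\Theta p(w)$. ∎

**Proposition 3.2.** *Let $Z$ be a directed cycle in a finite set $J$. There are a finite-dimensional real representation $\eta$ of the whole group $A(J)$, and an operator $\Lambda$ commuting with it, such that*
$$\operatorname{tr}(\Lambda\eta(g))\ne\operatorname{tr}\Lambda\qquad\text{for all }g\in A_Z\setminus\{1\}.$$

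*Proof.* Number the vertices of $Z$ as above. On $V^{\otimes J}$, let $R_{ij}$ be $R$ acting on the ordered pair of factors $(i,j)$. Let $z_i$ multiply a basis tensor by $z^d$, where $d$ is the degree of its $i$th factor. Define
$$\eta(x_{k1})=z_1R_{k1}z_1^{-1}=z_k^{-1}R_{k1}z_k,\qquad \eta(x_{ij})=R_{ij}\ \text{ for all other arrows}.$$
The two formulas for $\eta(x_{k1})$ agree because $R$ preserves degree.

The operators $R_{ij}$ satisfy (1), and the modification preserves the commutation relations. The braid relation between $x_{ik}$ and $x_{k1}$ follows by conjugating the unmodified relation by $z_1$. For $x_{k1}$ and $x_{1j}$, conjugate by $z_k^{-1}$. So $\eta$ is a representation.

On $(V^{\otimes k})_2$ we have $\Theta R_{k-1,k}\Theta^{-1}=z_1R_{k1}z_1^{-1}$. By Lemma 3.1, this $A_Z$-module is therefore $W_{k+1}$, pulled back by $\kappa$.

Put $U_d=(V^{\otimes J})_d$ and $m=|J|-k$. As $A_Z$-modules,
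$$U_1=(V^{\otimes k})_1\oplus\text{trivial},\qquad U_2=(V^{\otimes k})_2\oplus(V^{\otimes k})_1^{\oplus m}\oplus\text{trivial}.$$
Restrict $\eta$ to $U_2\oplus U_1$, and let $\Lambda$ act by $1$ on $U_2$ and by $-m$ on $U_1$. For $g\in A_Z$,
$$\operatorname{tr}(\Lambda\eta(g))-\operatorname{tr}\Lambda=\operatorname{tr}_{W_{k+1}}(\kappa(g))-\dim W_{k+1}.$$
Now use (3) and the injectivity of $\kappa$. ∎

## 4. Linearity of the virtual braid group

Fix a finite set $I$, and let $S$ be its set of arrows. We will express membership in a double coset as a commutation relation in a larger group.

### 4.1. Inserting strands

Enlarge $I$ to a set $J$ by adding four vertices $e_1,e_2,e_3,e_4$ for each arrow $e=x_{ij}\in S$. Let $P_e$ be the directed path
$$i\to e_1\to e_2\to e_3\to e_4\to j.$$
It generates a copy of $B_6$ in $A(J)$. Draw its six punctures on a line. Let $\alpha_e$ be the arc running from left to right, from $i$ to $j$, that passes above $e_1$, below $e_2$ and $e_3$, and above $e_4$. It crosses each of the segments
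$$\beta_e=[e_1,e_2],\qquad\beta'_e=[e_3,e_4]$$
exactly once. Let $\varphi(e)\in A_{P_e}$ be the half twist about $\alpha_e$.

This defines a homomorphism $\varphi:A(I)\to A(J)$. Disjoint arrows give disjoint paths, and hence commuting elements. If $e=x_{ij}$ and $f=x_{jk}$ with $i\ne k$, then $P_e\cup P_f$ is a path on eleven vertices. In its braid group, the arcs $\alpha_e$ and $\alpha_f$ meet only at $j$, so their half twists satisfy the braid relation.

Put $a_e=x_{e_1e_2}$ and $b_e=x_{e_3e_4}$. These are the half twists about $\beta_e$ and $\beta'_e$. Since disjoint arrows commute,
$$a_e\text{ and }b_e\text{ commute with }\varphi(A_{S-e}),\qquad a_eb_f=b_fa_e\ \text{ for all }e,f.\tag{5}$$

Let $C\subset S$ be a directed path or cycle. Let $Z$ be the union of the $P_e$ for $e\in C$. If $C$ is a path, add to $Z$ the arrow from its last vertex to its first. In both cases $Z$ is a directed cycle in $J$.

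**Lemma 4.1.** *Let $e,f\in C$ and $g\in A_C$. If $a_e$ commutes with $\varphi(g)b_f\varphi(g)^{-1}$, then $g\in A_{C-e}A_{C-f}$.*

*Proof.* All the elements in the commutation relation lie in $A_Z$. We view them through $\kappa$ as mapping classes of the punctured disk $D$ of §3.2.

The arcs $\alpha_c$, for $c\in C$, form an embedded arc or a circle around the center. Let $N$ be a thin regular neighborhood of their union. It is a disk or an annulus, and its punctures are exactly the vertices of $C$. The group $A_C$ acts on $N$ by half twists. This gives an injection of $A_C$ into the mapping class group of $N$ relative to its boundary, by Artin's theorem for a disk and by [KP] for an annulus.

Represent $\varphi(g)$ by a homeomorphism $\Phi$ supported in $N$. The sets $\delta=\beta_e\cap N$ and $\delta'=\beta'_f\cap N$ are disjoint proper arcs, crossing $\alpha_e$ and $\alpha_f$ respectively. This includes the case $e=f$.

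*Step 1: we may assume that $\Phi(\delta')$ misses $\delta$.* The half twists about $\beta_e$ and $\Phi(\beta'_f)$ commute. Their squares are the Dehn twists about the boundaries of neighborhoods of these arcs. Commuting Dehn twists have disjoint representative curves [FM, §3.3]. The two twice-punctured disks bounded by these curves have no puncture in common, so they are disjoint. Thus the arcs can be made disjoint by an isotopy in $D$.

Put the arcs in general position. They have no common endpoint, so if they meet, they form an unpunctured bigon [FM, §1.2]. All their intersections lie in $N$, and each arc meets $N$ in a single subarc. Hence the boundary of the bigon lies in $N$. Each component of $D\setminus N$ contains $\partial D$ or the central puncture, so the whole bigon lies in $N$. Removing innermost bigons by isotopies in $N$ proves the claim.

*Step 2: counting punctures.* Cut $N$ along $\delta$, and let $N_0$ be the resulting disk that contains $\delta'$. The arc $\Phi(\delta')$ has the same endpoints as $\delta'$ and also lies in $N_0$. We claim that the two arcs have equally many punctures on corresponding sides in $N_0$.

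If $N$ is a disk, this holds because $\Phi$ fixes $\partial N$. If $N$ is an annulus, lift to its universal covering strip. As $\Phi$ is isotopic to a product of half twists, it has a lift $\widetilde\Phi$ fixing both boundary lines. Let $L$ be the set of lifted punctures to the left of a chosen lift $\widetilde\delta'$.

A lifted half twist exchanges punctures in pairs. If $L'$ differs from $L$ by a finite set, the lifted half twist therefore moves the same finite number of punctures into $L'$ as out of it. By induction on word length,
$$|\widetilde\Phi L\setminus L|=|L\setminus\widetilde\Phi L|.$$
The arcs $\widetilde\delta'$ and $\widetilde\Phi(\widetilde\delta')$ lie in the same lift of $N_0$, so this is the required equality.

*Step 3: factoring $g$.* By Step 2, there is a homeomorphism $\Psi$ of the punctured disk $N_0$, fixing its boundary, that agrees with $\Phi$ on $\delta'$. Regard it as a homeomorphism of $N$, extending by the identity if necessary. Then $\Psi$ fixes $\delta$, and $\Psi^{-1}\Phi$ fixes $\delta'$.

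Cutting $N$ along $\delta$ gives one or two disks, whose braid groups are generated by the half twists about the $\alpha_c$ with $c\ne e$. So $\Psi$ represents an element of $A_{C-e}$. Likewise, $\Psi^{-1}\Phi$ represents an element of $A_{C-f}$. The injectivity noted above gives $g\in A_{C-e}A_{C-f}$. ∎

### 4.2. The faithful representation

**Theorem 4.2.** *The group $A(I)$ has a faithful framed representation that detects every subset of $S$.*

*Proof.* First let $C$ be a directed path or cycle, with associated cycle $Z$ in $J$. Take $\eta:A(J)\to GL(U)$ and $\Lambda$ from Proposition 3.2. Let $g\in A(I)$ act on $\operatorname{End}U\otimes\operatorname{End}U$ by conjugation by $\eta\varphi(g)$ in both factors. For all $e,f\in S$, set
$$v_f=\eta(b_f)\otimes\eta(b_f)^{-1}-1\otimes1,\qquad \ell_e(P\otimes Q)=\operatorname{tr}\big(\Lambda\,\eta(a_e)P\,\eta(a_e)^{-1}Q\big).$$
By (5), this is a framed representation. With $b=\varphi(g)b_f\varphi(g)^{-1}$, its coefficients are
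$$[g]_{ef}=\operatorname{tr}\big(\Lambda\,\eta(a_eba_e^{-1}b^{-1})\big)-\operatorname{tr}\Lambda.$$
Suppose $g\in A_C\setminus A_{C-e}A_{C-f}$. Then $e,f\in C$, and the commutator is a nontrivial element of $A_Z$ by Lemma 4.1. Proposition 3.2 gives $[g]_{ef}\ne0$. Thus $C$ is detected.

A generic sum now detects all directed paths and cycles. We show that it detects every clique $X$.

Two arrows are unrelated exactly when they share a tail, share a head, or are opposite. So $X$ is a vertex-disjoint union of directed paths and cycles. Suppose $g\in A_X\setminus A_{X-e}A_{X-f}$, so that $e,f\in X$. Let $C$ be the component containing $f$, and write $g=g_Cg'$ with $g_C\in A_C$ and $g'\in A_{X\setminus C}$. Then $g_C\notin A_{C-e}A_{C-f}$, and hence $[g]_{ef}=[g_C]_{ef}\ne0$.

Theorem 2.3 completes the proof. ∎

Inducing a faithful representation from a finite-index subgroup gives a faithful finite-dimensional representation. Since $A(\{1,\dots,n\})$ has index $n!$ in $VB_n$, this proves **Theorem A for $VB_n$**.

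## 5. Twisted braids and their double covers

Let $\Omega=\{\pm1,\dots,\pm n\}$ and $A=A(\Omega)$, with set of arrows $S$. Identify $VB_{2n}$ with $A\rtimes\operatorname{Sym}(\Omega)$. Define
$$\psi(\sigma_i)=x_{i,i+1}\,x_{-i-1,-i},\qquad\psi(\tau_i)=(i,i+1)(-i,-i-1),\qquad\psi(\gamma_i)=(i,-i).$$
This is the braid version of the orientation double cover of a twisted link [KK].

The relations of $VB_n$ hold separately on the positive and negative indices. Both sides of the T3 relation map to $x_{i+1,i}\,x_{-i,-i-1}$. The remaining relations follow directly from the action of the permutations. So $\psi$ is a homomorphism.

The relations among the $\tau_i$ and $\gamma_i$ present the signed permutation group $W$, and $\psi$ restricts to its faithful action on $\Omega$. This settles $n=1$, so assume $n\ge2$. For $|i|\ne|j|$, choose $w\in W$ with $w(1)=i$ and $w(2)=j$, and put
$$y_{ij}=w\sigma_1w^{-1}.$$
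This is well defined. Indeed, the pointwise stabilizer of $\{1,2\}$ is generated by the $\tau_k,\gamma_k$ with $k\ge3$, and these commute with $\sigma_1$.

The defining relations give $y_{i,i+1}=\sigma_i$ and $y_{ij}=y_{-j,-i}$. By conjugation, the $y_{ij}$ satisfy (1) whenever the indices have distinct absolute values. They generate a normal subgroup $G$ with $TVB_n=G\rtimes W$, and $\ker\psi\subset G$.

Let $\iota$ be the involution of $A$ given by $x_{ij}\mapsto x_{-j,-i}$. Index the generators of $G$ by the set $T$ of pairs $\{x_{ij},x_{-j,-i}\}$ with $|i|\ne|j|$. Call the two arrows of a pair its *lifts*. The map $\psi$ sends each generator to the product of its two commuting lifts. In particular, $\iota$ fixes $\psi(G)$ pointwise.

**Lemma 5.1.** *Let $X\subset T$, let $e,f\in T$, and let $g\in G_X\setminus G_{X-e}G_{X-f}$. Then there are lifts $\tilde e,\tilde f$ such that*
$$\psi(g)\notin A_{S-\tilde e}A_{S-\tilde f}.\tag{6}$$

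*Proof.* We first note two consequences of the symmetry $\iota$. If (6) holds for some lifts, then either one of the two lifts can be prescribed. If also $e=f$, then both can be taken equal to any prescribed lift $\tilde e$. Otherwise $\psi(g)$ would lie in $A_{S-\tilde e}$, hence also in $A_{S-\iota\tilde e}$, and so in all four double cosets.

Fix a representation of $A$ as in Theorem 4.2. Then (6) is equivalent to $[\psi(g)]_{\tilde e\tilde f}\ne0$. We use induction on $|X|$. Let $\widetilde X$ be the set of all lifts of elements of $X$.

*Case 1: $\widetilde X$ is a clique.* No component of $\widetilde X$ is preserved by $\iota$. A direction-reversing symmetry of a path or cycle fixes a vertex or an edge, whereas $i\ne-i$ and $\iota$ fixes no arrow of $\widetilde X$.

Thus $\widetilde X=Y\sqcup\iota Y$, where $Y$ is a union of components and its vertices have distinct absolute values. The assignment $x_{ij}\mapsto y_{ij}$ defines a surjection $\pi:A_Y\to G_X$, and $\psi\pi(h)=h\,\iota(h)$. Write $g=\pi(h)$. The hypothesis forces $e,f\in X$; take their lifts in $Y$. Then $h\notin A_{Y-\tilde e}A_{Y-\tilde f}$, so
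$$[\psi(g)]_{\tilde e\tilde f}=[h]_{\tilde e\tilde f}\ne0.$$

*Case 2: $\widetilde X$ contains unrelated arrows $\tilde a,\tilde b$.* They lift distinct elements $a,b\in X$. Replace $g$ by the product $g_1\cdots g_m$ from Lemma 2.2; this does not affect (6). If $m=1$, apply the induction hypothesis.

If $m\ge2$, let $\tilde c_i\in\{\tilde a,\tilde b\}$ lift $c_i$. By induction and the first paragraph, there are lifts $\tilde e,\tilde f$ for which
$$[\psi(g_1)]_{\tilde e\tilde c_1},\qquad[\psi(g_i)]_{\tilde c_i\tilde c_i}\ \ (1<i<m),\qquad[\psi(g_m)]_{\tilde c_m\tilde f}$$
are all nonzero. Bend along $\tilde a,\tilde b$. By Lemma 2.1, $[\psi(g)]^t_{\tilde e\tilde f}\ne0$ for some $t$. This implies (6). ∎

Given $g\in G\setminus\{1\}$, choose a minimal $X$ with $g\in G_X$, and take $e=f\in X$. Lemma 5.1 shows that $\psi(g)\ne1$. This proves **Theorem B**, and with it **Theorem A for $TVB_n$**. ∎

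## 6. Finite type invariants

The notation in this section is independent of Sections 2–5. By [Ba], $VP_n$ has generators $\lambda_{ij}$, in which strand $i$ crosses positively over strand $j$, and relations
$$\lambda_{ij}\lambda_{ik}\lambda_{jk}=\lambda_{jk}\lambda_{ik}\lambda_{ij},\qquad\lambda_{ij}\lambda_{kl}=\lambda_{kl}\lambda_{ij},$$
with distinct indices. Also $VB_n=VP_n\rtimes S_n$, where $S_n$ permutes indices.

We construct unipotent representations from Hopf algebras. We then show that they detect each braid, by deforming a finite combinatorial model of that braid.

### 6.1. Unipotent representations

Let $H$ be a connected graded Hopf algebra over $\mathbb Q$, finite-dimensional in each degree. Its antipode $S$ is bijective. Write $\varepsilon$ for its counit, and use Sweedler notation. On $M=H\otimes H$ define a right action and a right coaction by
$$(a\otimes b)x=a\otimes bx,\qquad a\otimes b\mapsto(a_{(1)}\otimes b_{(2)})\otimes S(b_{(1)})a_{(2)}b_{(3)}.$$
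This is a standard Yetter–Drinfeld module: the coaction sends $mx$ to $m_{(0)}x_{(2)}\otimes S(x_{(1)})m_{(1)}x_{(3)}$. Define mutually inverse operators on $M\otimes M$ by
$$R(m\otimes m')=m_{(0)}\otimes m'm_{(1)},\qquad R^{-1}(m\otimes m')=m_{(0)}\otimes m'S^{-1}(m_{(1)}).$$
Both $R_{12}R_{13}R_{23}$ and $R_{23}R_{13}R_{12}$ send $l\otimes m\otimes p$ to
$$l_{(0)}\otimes m_{(0)}l_{(1)}\otimes p\,m_{(1)}l_{(2)}.$$
Thus $\lambda_{ij}\mapsto R_{ij}$, together with permutation of factors, gives a degree-preserving right action of $VB_n$ on $M^{\otimes n}$.

**Lemma 6.1.** *The ideal $\mathcal J^{d+1}$ annihilates the degree-$d$ part of $M^{\otimes n}$. On this finite-dimensional space, $VP_n$ acts by unitriangular matrices in a suitable basis.*

*Proof.* Let $I=\ker\varepsilon$. Let $F^m$ be spanned by the tensors $\bigotimes_i(a_i\otimes b_i)$ with $b_i\in I^{m_i}$ and $\sum m_i\ge m$. The Hopf operations respect the $I$-adic filtration. The associated graded Hopf algebra is generated by the primitive elements $I/I^2$, so it is cocommutative.

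Consider
$$R\big((a\otimes b)\otimes(a'\otimes b')\big)=(a_{(1)}\otimes b_{(2)})\otimes\big(a'\otimes b'S(b_{(1)})a_{(2)}b_{(3)}\big).$$
Modulo higher filtration, we can replace $a_{(2)}$ by $\varepsilon(a_{(2)})$. By graded cocommutativity, we can then replace $b_{(2)}\otimes S(b_{(1)})b_{(3)}$ by $b\otimes1$. Hence $R_{ij}-1$ maps $F^m$ into $F^{m+1}$.

The degree-$d$ part of $F^{d+1}$ is zero, which proves unitriangularity. Permutations preserve the filtration, and the elements $\lambda_{ij}-1$ generate $\mathcal J$. So $\mathcal J$ raises the filtration, which proves the first statement. ∎

### 6.2. Over-then-under diagrams

An *OU diagram* is a virtual tangle diagram with $n$ open strands, each of which meets all its overcrossings before any undercrossing. We encode it as a finite set of signed crossings, together with lists $O_1,\dots,O_n$ and $U_1,\dots,U_n$. The list $O_i$ records the overcrossings of strand $i$ in **reverse** order. The list $U_i$ records its undercrossings in forward order. Each crossing occurs in one $O$-list and one $U$-list.

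A *cancelling pair* consists of two crossings of opposite signs that are adjacent in both an $O$-list and a $U$-list. Deleting such a pair is a Reidemeister II move.

The gliding procedure of Bar-Natan, Dancso and van der Veen [BDV] turns a word $\beta$ in the $\lambda_{ij}^{\pm1}$ into an OU diagram $D(\beta)$. In our encoding, it starts with the empty diagram and reads the word from left to right. To append $\lambda_{ij}$ when $U_i=(c_1,\dots,c_p)$, it glides the new crossing past $c_p,\dots,c_1$. The effect is as follows.

1. Put a new positive crossing $d$ at the front of $O_i$.
2. For each $c\in U_i$, create a crossing $c'$ of the same sign and a crossing $c''$ of the opposite sign. In its $O$-list, replace $c$ by $(c'',c,c')$ if $c$ is positive, and by $(c',c,c'')$ if $c$ is negative.
3. Append $(c_p'',\dots,c_1'',d,c_1',\dots,c_p')$ to $U_j$.

For $\lambda_{ij}^{-1}$, do the same, then reverse the list appended in step 3 and change the signs of its entries.

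We use the following theorem of Chterental [Ch], in the form proved in [BDV, §4].

**Theorem 6.2.** *The diagram $D(\beta)$, reduced by Reidemeister I and II moves, is a complete invariant of $\beta\in VP_n$. In particular, if deleting cancelling pairs makes $D(\beta)$ empty, then $\beta=1$.*

This diagram also computes the action of §6.1.

**Lemma 6.3.** *The crossings of $D(\beta)$ carry integers $k(c)$, independent of $H$, with $\operatorname{sgn}c=(-1)^{k(c)}$ and*
$$\Big(\bigotimes_i(a_i\otimes1)\Big)\beta=\sum\bigotimes_i\Big(a_{i,0}\otimes\prod_{c\in U_i}S^{k(c)}(a_c)\Big).\tag{7}$$
*Here the iterated coproduct of $a_i$ is written $\sum a_{i,0}\otimes\bigotimes_{c\in O_i}a_c$, and all products follow list order.*

*Proof.* Use induction on the length of the word. Applying $R_{ij}$ splits a new factor $a_d$ off $a_{i,0}$. This is step 1, with $k(d)=0$.

It also applies the double coproduct to $b=\prod_{c\in U_i}S^{k(c)}(a_c)$. Call the pieces contributed by $c$ to $b_{(1)},b_{(2)},b_{(3)}$ respectively $c'',c,c'$. The map $S^{k(c)}$ preserves the order of a coproduct when $k(c)$ is even and reverses it when $k(c)$ is odd. This is step 2.

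Finally, the product on strand $j$ is multiplied on the right by $S(b_{(1)})a_db_{(3)}$. This is step 3, with $k(c')=k(c)$ and $k(c'')=k(c)+1$. For $R_{ij}^{-1}$, one applies $S^{-1}$ to this last product. That reverses its factors and lowers their labels by one. ∎

### 6.3. A finite model

Let $X,Y$ be finite sets. Given elements
$$r_c=\sum r_c^O\otimes r_c^U\in\operatorname{End}(\mathbb Q^X)\otimes\operatorname{End}(\mathbb Q^Y)$$
indexed by the crossings of an OU diagram $D$, define the state sum
$$\mathcal Z(D;r_c)=\sum\ \bigotimes_i\Big(\prod_{c\in O_i}r_c^O\Big)\otimes\bigotimes_i\Big(\prod_{c\in U_i}r_c^U\Big).$$

Write $r^{\mathsf t}$ for the transpose in the first tensor factor only. Call $r$ *bireversible* if both $r$ and $r^{\mathsf t}$ are permutation matrices. The inverse of a permutation matrix is its full transpose, so in this case
$$(r^{-1})^{\mathsf t}=(r^{\mathsf t})^{-1}.\tag{8}$$
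Put $\mathcal Z_r(D)=\mathcal Z(D;r^{\operatorname{sgn}c})$. This is unchanged by deleting a cancelling pair. If the pair has the same order in both lists, use $r^{\pm1}r^{\mp1}=1$. If it has opposite orders, use (8).

The proof of the next lemma completes a square complex by reflections, in the spirit of Wise [Wi].

**Lemma 6.4.** *If $D$ is nonempty and has no cancelling pair, then $\mathcal Z_r(D)\ne1$ for some finite sets $X,Y$ and some bireversible $r$.*

*Proof.* A *tile* is a quadruple $(x_0,x_1;y_0,y_1)$. Its four *corners* are the quadruples $(x_\alpha,\alpha;y_\beta,\beta)$, for $\alpha,\beta\in\{0,1\}$.

A list with $p$ entries has $p+1$ gaps, including its two ends. Let $P$ be the set of gaps in all $O$-lists, and $Q$ the set of gaps in all $U$-lists. Assign to each crossing the tile $(p_0,p_1;q_0,q_1)$ of its adjacent gaps. Order both pairs from left to right for a positive crossing, and from right to left for a negative one.

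No two of these tiles share a corner. Two crossings with a common corner would be adjacent in both lists and have opposite signs, so they would form a cancelling pair.

Let $X=P\sqcup\bar P$ and $Y=Q\sqcup\bar Q$, where bars denote new copies. Fold $X\times\{0,1\}$ onto $P\times\{0,1\}$ by sending $(\bar p,\alpha)$ to $(p,1-\alpha)$, and do the same for $Y$. This gives a four-to-one map on corners. Form a set $\mathcal T$ of tiles as follows.

- For each crossing tile, take the four tiles obtained by optionally replacing $(p_0,p_1)$ by $(\bar p_1,\bar p_0)$, and optionally replacing $(q_0,q_1)$ by $(\bar q_1,\bar q_0)$. Their sixteen corners are exactly the preimages of the four original corners.
- For each corner $(p,\alpha;q,\beta)$ over $P,Q$ that belongs to no crossing tile, take the tile with $x_\alpha=p$, $x_{1-\alpha}=\bar p$, $y_\beta=q$ and $y_{1-\beta}=\bar q$. Its corners are exactly the four preimages of the missing corner.

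Every corner over $X,Y$ now belongs to exactly one tile of $\mathcal T$. Using matrix units, set
$$r=\sum_{\mathcal T}E_{x_0x_1}\otimes E_{y_0y_1}.$$
The corners with $\alpha=\beta$ show that $r$ is a permutation matrix. Those with $\alpha\ne\beta$ show the same for $r^{\mathsf t}$.

Consider the entry of $\mathcal Z_r(D)$ whose row is indexed by the first gaps of the $2n$ lists, and whose column is indexed by their last gaps. It is off the diagonal because $D$ is nonempty. It is a sum of nonnegative terms, and labeling each gap by itself contributes $1$. Hence $\mathcal Z_r(D)\ne1$. ∎

### 6.4. Proof of Theorem C

Let $\beta\in VP_n$ be nontrivial. Choose a word for it, and put $D=D(\beta)$. By Theorem 6.2, deleting cancelling pairs for as long as possible leaves a nonempty diagram. By Lemma 6.4, there is a bireversible $r$ with
$$\mathcal Z_r(D)\ne1.\tag{9}$$

Let $H$ be the free associative $\mathbb Q$-algebra on symbols $u^{(m)}_{xx'}$ of degree $m$, for $m\ge1$ and $x,x'\in X$. Put
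$$u_{xx'}(h)=\delta_{xx'}+\sum_{m\ge1}h^mu^{(m)}_{xx'},\qquad\Delta u_{xx'}(h)=\sum_{w\in X}u_{xw}(h)\otimes u_{wx'}(h).$$
This makes $H$ a connected graded bialgebra, and hence a Hopf algebra. It is finite-dimensional in each degree. We claim that $\beta$ acts nontrivially on the corresponding space $M^{\otimes n}$.

Since $H$ is free, there is an algebra map $\theta:H\to\operatorname{End}(\mathbb Q^Y)$ such that
$$\sum_{x,x'}E_{xx'}\otimes\theta(u_{xx'}(h))=1+h(r-1).$$
For $k\in\mathbb Z$, define a matrix over $\mathbb Q[[h]]$ by
$$r_k(h)=\sum_{x,x'}E_{xx'}\otimes\theta\big(S^ku_{xx'}(h)\big).$$
Apply $\theta S^k$ to the antipode identity $\sum_wu_{xw}S(u_{wx'})=\delta_{xx'}$. Even powers of $S$ preserve products and odd powers reverse them. Therefore
$$r_kr_{k+1}=1\quad(k\text{ even}),\qquad r_{k+1}^{\mathsf t}\,r_k^{\mathsf t}=1\quad(k\text{ odd}).$$
Start from $r_0=1+h(r-1)$ and use induction in both directions. By (8), each matrix that must be inverted is invertible at $h=1$. So every $r_k(h)$ is the Taylor series of a rational matrix function that is regular at $h=1$, with
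$$r_k(1)=r^{(-1)^k}.$$

Suppose $\beta$ acts trivially. In (7), take $a_i=u_{x_ix_i'}(h)$, and apply $\varepsilon\otimes\theta$ to each copy of $M$. As the indices $x_i,x_i'$ vary, the resulting equations say exactly that
$$\mathcal Z\big(D;r_{k(c)}(h)\big)=1.$$
This identity of power series is also an identity of rational functions. Setting $h=1$ gives $\mathcal Z_r(D)=1$, contradicting (9). This proves the claim.

Thus $\beta$ acts nontrivially in some degree $d$. By Lemma 6.1, it survives in a group of rational unitriangular matrices, which is torsion-free nilpotent. So $VP_n$ is residually torsion-free nilpotent.

Lemma 6.1 also shows that the matrix entries of these representations of $VB_n$ have finite type. They distinguish any two distinct braids with the same underlying permutation, since the quotient of such braids is pure. Braids with different permutations are distinguished by an invariant that vanishes on $\mathcal J$ itself.

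Finally, the ideal $\mathcal J$ for $VB_{2n}$ is the kernel of $\mathbb Q[VB_{2n}]\to\mathbb Q[S_{2n}]$. The braids $\psi(\sigma_i^{\pm1})$ and $\psi(\tau_i)$ have the same underlying permutation. So $\psi$ carries $\mathcal J$ into $\mathcal J$, and finite type invariants pull back to finite type invariants. By Theorem B, these distinguish all elements of $TVB_n$. ∎
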